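# Minimizing Movement: Approximation and Coarse Treewidth

Claude

*Autonomous unpublished manuscript*

**Abstract**

We study movement problems in which $k$ agents must take up a prescribed communication pattern in a large environment. Demaine, Hajiaghayi, and Marx showed that treewidth decides whether such problems are fixed-parameter tractable. We ask what can be done for the intractable patterns if the communication range may be stretched. For every class of patterns, we determine up to a constant factor which stretches can be achieved in fixed-parameter time, assuming FPT $\neq$ W[1]. In particular, constant stretch is achievable exactly when the patterns are uniformly quasi-isometric to graphs of bounded treewidth.

The lower bound rests on two results in coarse graph theory. First, we prove a conjecture of Abrishami et al.: if all weightings of a graph have balanced separators covered by few small balls, then the graph has a tree decomposition whose bags are covered by few small balls. Second, we show that a graph without such a decomposition contains a large fractional clique that is spread out in the metric. This gives a substitute for the coarse grid theorem, which is known to be false.

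## 1 Introduction

Suppose that a small team of robots has to establish a network in a large terrain. Each robot has a role, certain pairs of roles must be able to communicate, and each robot has its own cost of reaching each location. The team is much smaller than the terrain, so we aim for running time $f(k)\cdot n^{O(1)}$, where $k$ is the number of robots and $n$ is the number of locations.

Demaine, Hajiaghayi, and Marx [4], building on a theorem of Grohe [7], found the boundary of what can be done exactly. Required patterns of bounded treewidth lead to tractable problems, and unbounded treewidth leads to W[1]-hard ones. The hard side includes many formations that one would like to build, such as

1. teams in which everyone can reach everyone else directly;
2. hierarchies of such teams;
3. grids; and
4. expanders and other robust low-degree topologies.

In practice, a radio can often be made somewhat stronger. We therefore compare a solution that may use links of length $s$ against the cheapest solution that uses links of length $1$. For the first formation, $s=2$ suffices: guess the position of one robot and bring the others next to it. For which patterns does a constant $s$ suffice, and how large must $s$ be for the others?

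In this paper, we answer both questions for every class of patterns. The answer is given by *coarse treewidth*, in which a bag of a tree decomposition is measured by the number of balls needed to cover it. Nguyen, Scott, and Seymour [12] and Hickingbotham [8] showed that bounded coarse treewidth is the same as being quasi-isometric to a graph of bounded treewidth. Our algorithm is a short consequence of their theorem.

The difficulty lies in the lower bound. Exact lower bounds come from the grid minor theorem [14]. Once links can be stretched, a grid minor is useful only if its parts are far apart. Georgakopoulos and Papasoglu [6] conjectured that large coarse treewidth forces such a "fat" grid, but Albrechtsen and Davies [2] disproved this. The coarse version of Menger's theorem fails as well [13]. Even the equivalence between small balanced separators and small width was only conjectured in the coarse setting, by Abrishami, Czyżewska, Kluk, Pilipczuk, Pilipczuk, and Rzążewski [1]. We prove their conjecture, and then use it to find a fractional obstruction that is strong enough for hardness. We know of no earlier proof of either statement.

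Fractional embeddings of cliques were used for exact constraint satisfaction by Marx [11], Fan, Koutris, and Zhao [5], and Lanzinger [10]. Our reduction borrows from this line of work the idea of splitting a value into many pieces that travel along different routes. Applied to the hypergraph of balls, those results give routes that may jump across a ball. We need routes that follow actual edges, while their congestion is still measured on whole balls.

Section 2 states the results for constant stretch, and Section 3 states them in general, together with the two structure theorems. Section 4 fixes the definitions. The proofs are in Sections 5–7.

## 2 Simplified Results

A *formation problem* is specified by a class $\mathcal P$ of graphs, called *patterns*. An instance consists of a pattern $H\in\mathcal P$, whose $k$ vertices are the agents, an $n$-vertex environment $G$, and a movement cost function for each agent. A *placement* puts the agents on distinct vertices of $G$. Its *stretch* is the largest distance in $G$ between two agents that are adjacent in $H$. We call a placement *exact* if its stretch is at most $1$.

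A *$(w,r)$-decomposition* of $H$ is a tree decomposition in which every bag is contained in the union of at most $w$ balls of radius $r$. The class $\mathcal P$ has *bounded coarse treewidth* if, for some $w$ and $r$, all its members have $(w,r)$-decompositions.

**Theorem 2.1.** *If $\mathcal P$ has bounded coarse treewidth, then there is a constant $\alpha$ with the following property. Whenever an exact placement exists, we can find in time $f(k)\cdot n^{O(1)}$ a placement of stretch at most $\alpha$ that costs no more than the cheapest exact placement.*

In every other case, no constant is achievable.

**Theorem 2.2.** *If $\mathcal P$ is recursively enumerable and does not have bounded coarse treewidth, then for every constant $\alpha$ it is W[1]-hard to distinguish instances with an exact placement of cost $0$ from instances in which every placement of cost $0$ has stretch greater than $\alpha$.*

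### 2.1 Applications of Simplified Results

**Example: TEAM HIERARCHY** The pattern is a chordal graph, that is, a collection of cliques glued together in a tree-like way. These patterns have unbounded treewidth, so the exact problem is W[1]-hard. They have tree decompositions whose bags are cliques, and these are $(1,1)$-decompositions. By Theorem 2.1, constant stretch is achievable. □

**Example: BOUNDED DEGREE** If the patterns have bounded degree, then balls of bounded radius have bounded size. Thus bounded coarse treewidth coincides with bounded treewidth. By Theorem 2.2, if the exact problem is hard, then so is every constant stretch. □

**Example: INTERCHANGEABLE AGENTS** In the basic model of [4], the agents have no roles and must induce some member of a decidable property $\mathcal G$ that is closed under edge addition. Suppose that the edge-minimal members of $\mathcal G$ have bounded coarse treewidth. We apply Theorem 2.1 to every minimal member with $k$ vertices and every assignment of its vertices to the agents. This gives a movement, no more expensive than the exact optimum, after which the agents induce a member of $\mathcal G$ in the power graph $G^\alpha$. □

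## 3 Main Results

We now let the stretch depend on the pattern. Let $\rho$ be a computable function that assigns a positive integer to every graph. We say that $\mathcal P$ is *$\rho$-decomposable* if there is a constant $\kappa$ such that every $H\in\mathcal P$ has a $(\kappa,\kappa\rho(H))$-decomposition. Theorems 2.1 and 2.2 are the case $\rho=1$ of the following two theorems.

**Theorem 3.1.** *If $\mathcal P$ is $\rho$-decomposable, then, whenever an exact placement exists, we can find in time $f(k)\cdot n^{O(1)}$ a placement of stretch $O(\rho(H))$ that costs no more than the cheapest exact placement.*

**Theorem 3.2.** *If $\mathcal P$ is recursively enumerable and not $\rho$-decomposable, then for every positive integer $\alpha$ it is W[1]-hard to distinguish instances with an exact placement of cost $0$ from instances in which every placement of cost $0$ has stretch greater than $\alpha\rho(H)$. This holds even if cost $0$ simply means that every agent moves at most $\alpha\rho(H)$ steps in $G$.*

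The proof of Theorem 3.2 uses the following obstruction. Each of $K$ values is split into $m$ pieces, every two values are brought together completely at some vertex, and no ball sees more than three values' worth of pieces.

**Definition 3.3.** *A $K$-scaffold of radius $r$ in $H$ consists of an integer $m\ge1$, vertices $z_{ab}=z_{ba}$ for distinct $a,b\in[K]$, and connected vertex sets $X_{a,i}$ for $a\in[K]$ and $i\in[m]$, such that*

- (S1) *$z_{ab}\in X_{a,i}$ for all $a\neq b$ and all $i$; and*
- (S2) *every ball of radius $r$ meets $X_{a,i}$ for at most $3m$ pairs $(a,i)$.*

**Theorem 3.4.** *For every $K\ge4$ there is a $\kappa(K)$ such that, for every integer $r\ge1$, every graph has a $K$-scaffold of radius $r$ or a $(\kappa(K),\kappa(K)r)$-decomposition. Conversely, a graph with a $K$-scaffold of radius $r$ has no $(w,r)$-decomposition with $w<K/3$.*

The first step toward Theorem 3.4 is the conjecture of Abrishami et al. [1], which we obtain with polynomial bounds.

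**Theorem 3.5.** *Let $w\ge2$ and $r\ge1$ be integers. If every weight function on $H$ has a balanced separator contained in the union of at most $w$ balls of radius $r$, then $H$ has a $(15w^4,30w^3r)$-decomposition.*

It was shown in [1] that the same hypothesis gives an $(O(w\log k),r)$-decomposition of a $k$-vertex graph, and also one with $O(w^2\log w)$ balls of radius $r(\log w+\log\log k+O(1))$. The conjecture itself was proved there for bounded doubling dimension.

### 3.1 Applications of Main Results

**Example: GRID** The pattern is an $h\times h'$ grid with $h\le h'$. Pairs of consecutive columns form a $(1,h)$-decomposition, so stretch $O(h)$ is achievable. For $i\le h$, consider the union of row $i$ and column $i$. These $h$ connected sets pairwise intersect, so in any tree decomposition some bag meets all of them. A ball of radius $r$ meets at most $4r+2$ of them, so a $(w,r)$-decomposition needs $w(4r+2)\ge h$. By Theorem 3.2, every computable stretch $o(h)$ is W[1]-hard. □

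**Example: EXPANDER** The patterns are a recursively enumerable infinite family of bounded-degree expanders. They have diameter $O(\log k)$ and treewidth $\Omega(k)$, while a ball of radius $o(\log k)$ has $k^{o(1)}$ vertices. Thus stretch $O(\log k)$ is achievable, and every computable stretch $o(\log k)$ is W[1]-hard. □

The structure theorems also give a purely combinatorial characterization.

**Corollary 3.6.** *The following are equivalent for a class $\mathcal P$ of graphs.*

1. *$\mathcal P$ has bounded coarse treewidth.*
2. *For some $w$ and $r$, every weight function on every $H\in\mathcal P$ has a balanced separator contained in at most $w$ balls of radius $r$.*
3. *For some $K\ge4$ and $r\ge1$, no $H\in\mathcal P$ has a $K$-scaffold of radius $r$.*

*Proof.* For every weight function, some bag of a tree decomposition is a balanced separator, so (1) implies (2). Theorem 3.5 gives the converse. Theorem 3.4 shows that (1) and (3) are equivalent. □

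## 4 Model and Definitions

Graphs are finite and undirected, and $[K]=\{1,\dots,K\}$. We write $B(v,r)$ for the set of vertices at distance at most $r$ from $v$, and $N(C)$ for the set of vertices outside $C$ that have a neighbor in $C$. The graph $H^r$ joins any two vertices at distance at most $r$ in $H$. Distances between vertices of $H$ are measured in $H$ unless we say otherwise.

**Definition 4.1.** *An instance of the* formation problem *for $\mathcal P$ consists of a pattern $H\in\mathcal P$, a graph $G$, and a function $c_v:V(G)\to\mathbb Z_{\ge0}$ for each $v\in V(H)$. The parameter is $k=|V(H)|$. A* placement *is an injective map $x:V(H)\to V(G)$. Its* cost *is $\sum_v c_v(x(v))$, and its* stretch *is $\max_{uv\in E(H)}\operatorname{dist}_G(x(u),x(v))$.*

**Definition 4.2.** *A* weight function *on $H$ is a map $\mu:V(H)\to\mathbb R_{\ge0}$. A set $S$ is a* balanced separator *for $\mu$ if every component of $H-S$ has weight at most $\mu(V(H))/2$.*

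**Definition 4.3.** *A map $\phi:V(H)\to V(F)$ is an* $L$-quasi-isometry *if every vertex of $F$ is within distance $L$ of the image of $\phi$ and, for all $u,v\in V(H)$,*

$$\operatorname{dist}_F(\phi(u),\phi(v))\le L\operatorname{dist}_H(u,v)+L,\qquad \operatorname{dist}_H(u,v)\le L\operatorname{dist}_F(\phi(u),\phi(v))+L.$$

We use two standard facts about tree decompositions. The bags that meet a connected set form a subtree. Consequently, every family of pairwise intersecting connected sets is met by a single bag.

## 5 Main Algorithm

The algorithm replaces the pattern by a graph of bounded treewidth, whose vertices act as imaginary relays. It relies on the following result.

**Theorem 5.1** ([8, 12]). *For all $w$ and $r$ there is an integer $L\ge1$ such that every graph with a $(w,r)$-decomposition has an $L$-quasi-isometry to a graph of treewidth at most $L$.*

For a disconnected graph, we apply the theorem to each component.

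*Proof (of Theorem 3.1).* Let $r=\kappa\rho(H)$, and take a $(\kappa,r)$-decomposition of $H$. Replace each bag by the set of vertices within distance $r$ of it. The new bags containing $v$ correspond to the old bags meeting the connected set $B(v,r)$, so they form a subtree. Any two vertices within distance $r$ now share a bag. We thus obtain a $(\kappa,2)$-decomposition of $H^r$.

By Theorem 5.1, there is an $L$-quasi-isometry $\phi$ from $H^r$ to a graph $F$ of treewidth at most $L$, where $L$ depends only on $\kappa$. We find $F$ and $\phi$ by exhaustive search, in time depending only on $H$. Let $D=(2L^2+2L)r$. We choose a position $x(v)\in V(G)$ for each agent $v$, and a position $y(u)\in V(G)$ for each $u\in V(F)$, subject to

1. $\operatorname{dist}_G(y(u),y(u'))\le D$ for every edge $uu'$ of $F$; and
2. $\operatorname{dist}_G(x(v),y(\phi(v)))\le D$ for every agent $v$.

*Every exact placement $x$ extends to a solution.* For $u\in V(F)$, choose an agent $\psi(u)$ with $\operatorname{dist}_F(u,\phi(\psi(u)))\le L$, and let $y(u)=x(\psi(u))$. If $uu'$ is an edge of $F$, then $\psi(u)$ and $\psi(u')$ are within distance $L(2L+1)+L$ in $H^r$. Similarly, $v$ and $\psi(\phi(v))$ are within distance $L^2+L$ in $H^r$. Both pairs are therefore within distance $D$ in $H$, and an exact placement does not increase distances.

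*Every solution has small stretch.* If $vv'$ is an edge of $H$, then $\operatorname{dist}_F(\phi(v),\phi(v'))\le2L$. Hence $\operatorname{dist}_G(x(v),x(v'))\le(2L+2)D=O(\rho(H))$.

The constraint graph is $F$ with pendant vertices attached, so it has treewidth at most $L$. Standard dynamic programming finds a solution minimizing $\sum_v c_v(x(v))$ in time $f(k)\cdot n^{O(L)}$, even if every agent is restricted to a list of positions.

To make $x$ injective, we use color coding [3]. In time $f(k)\cdot n^{O(1)}$ we can construct a family of colorings $V(G)\to V(H)$ such that, for every injective $x$, some coloring gives $x(v)$ color $v$ for all $v$. For each coloring, we restrict agent $v$ to the vertices of color $v$ and solve the problem above. We return the cheapest solution found. □

## 6 Main Hardness Proof

In this section, we derive Theorem 3.2 from Theorem 3.4. Every vertex of the pattern stores the pieces whose sets lie near it. A short detour then cannot lose the value of a piece.

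*Proof (of Theorem 3.2).* We reduce from CLIQUE. Let $\Gamma$ be a graph with $\nu$ vertices in which we seek a clique of size $K\ge4$.

As $\mathcal P$ is not $\rho$-decomposable, some $H\in\mathcal P$ has no $(\kappa(K),\kappa(K)r)$-decomposition, where $r=\alpha\rho(H)$. By Theorem 3.4, this $H$ has a $K$-scaffold of radius $r$. We find such a pattern and scaffold by enumeration, in time depending only on $K$. Every set $X_{a,i}$ has at least two vertices: otherwise all the vertices $z_{ab}$ with $b\ne a$ would coincide, and this vertex would lie in all $Km>3m$ sets.

Let $\sigma=\lceil\nu^{1/m}\rceil$, and encode the vertices of $\Gamma$ by distinct strings in $[\sigma]^m$. For $v\in V(H)$, let

$$I(v)=\{(a,i): X_{a,i}\cap B(v,r)\neq\emptyset\}.$$

We first define a graph $G_0$. Its vertices are the pairs $(v,g)$ with $v\in V(H)$ and $g:I(v)\to[\sigma]$ that satisfy one condition: if $v=z_{ab}$, then the strings $(g(a,i))_{i\in[m]}$ and $(g(b,i))_{i\in[m]}$ encode adjacent vertices of $\Gamma$. These strings are defined by (S1). We join $(v,g)$ and $(v',g')$ if $vv'\in E(H)$ and the functions $g,g'$ agree on $I(v)\cap I(v')$. By (S2), $G_0$ has at most $k\sigma^{3m}\le k\,8^m\nu^3$ vertices.

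To obtain $G$, add a start vertex $s_v$ for each agent $v$. Join it to every vertex of the form $(v,g)$ by a new path of length $r$. Moving agent $v$ costs $0$ if it stays within distance $r$ of $s_v$, and $1$ otherwise. The positions of cost $0$ are thus $s_v$ and the vertices of its own paths. The construction takes time $f(K)\cdot\nu^{O(1)}$.

Suppose that $\Gamma$ has a clique $u_1,\dots,u_K$. Let $g(a,i)$ be the $i$th symbol of the code of $u_a$. Moving each agent $v$ to $(v,g|_{I(v)})$ gives an exact placement of cost $0$.

Conversely, consider a placement of cost $0$ and stretch at most $r$. Let $vv'$ be an edge of $H$, and let $P$ be a path of length at most $r$ between the positions of $v$ and $v'$. Every start vertex is at distance more than $r$ from at least one of these two positions, so $P$ contains no start vertex. Hence every agent $v$ that is not isolated in $H$ lies on the path to a unique vertex $(v,g_v)$. Moreover, $P$ contains a path of $G_0$ from $(v,g_v)$ to $(v',g_{v'})$.

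Now let the edge $vv'$ lie inside $X_{a,i}$. The first coordinates along this path of $G_0$ form a walk of length at most $r$ in $H$ that starts at $v$. Every vertex $v''$ of the walk therefore has $(a,i)\in I(v'')$, and the value of $(a,i)$ is preserved at each step. Thus $g_v(a,i)=g_{v'}(a,i)$.

As $X_{a,i}$ is connected, $g_v(a,i)$ takes a single value $g(a,i)$ on all of $X_{a,i}$. By (S1) and the condition at $z_{ab}$, the strings $g(a,\cdot)$ and $g(b,\cdot)$ encode adjacent vertices for all $a\neq b$. So $\Gamma$ has a clique of size $K$. □

## 7 Structure Theorems

We prove Theorem 3.5 in Section 7.1. Sections 7.2 and 7.3 turn a weight function without a good balanced separator into a scaffold.

### 7.1 From Separators to Decompositions

We build the decomposition from the top down, keeping the boundary of the unprocessed part covered by balls. As in [1], we use balls of varying radii, merge crowded balls, and track an exponential potential. In [1], the potential grows with the depth of the recursion, and the radii grow with it. Our new ingredient is Claim 7.1: a potential that has boundedly many terms and grows in small steps can never pass a sufficiently large power.

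*Proof (of Theorem 3.5).* Let $M=14w^4$ and $J=29w^3+3$. A *disk* is a pair $(z,j)$, where the *center* $z$ is a vertex and the *rank* $j$ is a nonnegative integer. It *covers* $B(z,jr)$ and has *value* $w^j$. A multiset of disks is *light* if it has at most $M$ members and total value less than $w^J$. In particular, all ranks in a light family are less than $J$.

**Claim 7.1.** *The total value of a light family is less than $w^J-w^3$.*

*Proof.* The total value is a sum of at most $M$ powers of $w$, so the sum of its digits in base $w$ is at most $M$. Every integer in the interval $[w^J-w^3,w^J)$ has $J-3$ digits equal to $w-1$. Its digit sum is therefore at least $29w^3(w-1)>M$. □

We simplify families by two rules.

- (R1) If two members $(z,j)$ and $(z',j')$ satisfy $\operatorname{dist}(z,z')\le(j'-j)r$, delete the first.
- (R2) If $w^3$ members of the same rank $j$ have centers in $B(p,3r)$ for some vertex $p$, replace them by $(p,j+3)$.

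Each rule decreases the number of disks, does not increase the total value, and keeps every covered vertex covered. So we may assume that neither rule applies to a given light family. Then every ball $B(p,3r)$ contains the centers of fewer than $6w^3$ disks. Indeed, these centers are within distance $6r$ of each other, so their ranks differ by at most $5$ by (R1), and each rank occurs fewer than $w^3$ times by (R2).

We prove the following statement by induction on $|C|$.

> If $C$ is a nonempty connected set and $N(C)$ is covered by a light family $\mathcal B$, then $H[C\cup N(C)]$ has a rooted tree decomposition whose root bag contains $N(C)$ and whose bags are each contained in $15w^4$ balls of $H$ of radius $30w^3r$.

Applying this to the components of $H$, with the empty family, proves the theorem.

Simplify $\mathcal B$, and give each vertex weight equal to the number of disks centered at it. Let $S$ be a balanced separator contained in the balls $B(p,r)$, $p\in P$, where $|P|\le w$. Pick any $v\in C$, and let the root bag be $N(C)\cup(S\cap C)\cup\{v\}$. It is contained in $M+w+1\le15w^4$ balls of radius $Jr\le30w^3r$.

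Let $C'$ be a component of $H[C\setminus(S\cup\{v\})]$. The set $N(C')$ is contained in the root bag, and $|C'|<|C|$. It suffices to cover $N(C')$ by a light family, since we can then attach the decomposition given by induction below the root.

Let $C^*$ be the component of $H-S$ that contains $C'$. Then

$$N(C')\subseteq S\cup\{v\}\cup(N(C)\cap C^*).$$

Call a disk of $\mathcal B$ *kept* if its center lies in $C^*$ or within distance $3r$ of $P$, and *dropped* otherwise. As $S$ is balanced, at most $M/2+6w^4$ disks are kept.

Suppose that a dropped disk $(z,j)$ covers a vertex $u\in C^*$. A shortest path from $z$ to $u$ contains a vertex $s\in S$, and $s\in B(p,r)$ for some $p\in P$. We have $\operatorname{dist}(z,s)>2r$, so $j\ge1$ and

$$\operatorname{dist}(p,u)\le r+\operatorname{dist}(s,u)\le r+jr-2r=(j-1)r.$$

Let $j^*$ be the largest rank of a dropped disk that covers a vertex of $C^*$, if there is such a disk. Then $N(C')$ is covered by the family consisting of

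1. the kept disks;
2. the disks $(p,j^*-1)$ for $p\in P$, if $j^*$ is defined; and
3. the disks $(p,1)$ for $p\in P$, together with $(v,0)$.

This family has at most $M/2+6w^4+2w+1\le M$ members. The disks in (2) have total value at most $w^{j^*}$, which is the value of a dropped disk. The disks in (3) have total value at most $w^2+1\le w^3$. By Claim 7.1, the new total value is less than $w^J$, so the family is light. □

### 7.2 Padded Partitions

We adapt the iterated breadth-first chopping of Klein, Plotkin, and Rao [9]. Each search runs in a neighborhood of the current part, and these neighborhoods shrink from round to round. This keeps the search trees of different rounds far apart in $H$.

**Lemma 7.2.** *Let $t,q,r$ be positive integers and let $R=t(4q+4t+3)r$. Every graph $H$ satisfies one of the following.*

1. *There are connected sets $T_1,\dots,T_t$, pairwise at distance more than $2r$, and connected sets $Y_1,\dots,Y_t$, pairwise at distance more than $2r$, such that every $T_i$ meets every $Y_j$.*
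2. *There is a list of $q^t$ partitions of $V(H)$ into connected sets of diameter at most $R$ in $H$, such that every ball of radius $r$ lies inside a single part in all but at most a $t/q$ fraction of the partitions.*

*Proof.* Let $\Delta=2rq$ and $d_i=2r(t+1-i)$. We construct one partition for each vector $(s_1,\dots,s_t)\in\{0,\dots,q-1\}^t$, starting with the single part $V(H)$.

In round $i$, for $i=1,\dots,t$, we refine each current part $P$ as follows. Consider the subgraph induced by the vertices within distance $d_i$ of $P$. In each component $U$ of this subgraph, fix a root independently of $s_i$. Let the *level* $\lambda(v)$ of $v\in U$ be its distance from the root in $H[U]$. Split $P$ according to the component containing $v$ and the value of

$$\lfloor(\lambda(v)+2rs_i)/\Delta\rfloor.$$

After round $t$, split every part into its connected components.

Suppose that a ball of radius $r$ lies inside one part before round $i$. Then it lies in one component $U$, and its levels differ by at most $2r$. Hence at most one of the $q$ values of $s_i$ splits it. The final step does not split it, because it is connected. So the ball is split in at most a $t/q$ fraction of the partitions. If all final parts have diameter at most $R$, we obtain (2).

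Otherwise, let $F$ be a final part of diameter more than $R$. Let $P_0\supseteq P_1\supseteq\dots\supseteq P_t\supseteq F$ be the parts containing it, where $P_i$ is the part after round $i$. Let $U_i$ and $\lambda_i$ be the component and level function used to form $P_i$, and let $a_i$ be the least level on $P_i$. All levels on $P_i$ are less than $a_i+\Delta$.

Put $y=\Delta+d_1=2r(q+t)$. If $a_i\le d_i$, then $P_i$ would have diameter at most $2y\le R$. So $a_i>d_i$, and the set

$$T_i=\{v\in U_i:\lambda_i(v)<a_i-d_i\}$$

is nonempty and connected. Every vertex of $P_i$ is within distance $\Delta+d_i\le y$ of $T_i$.

A path of length at most $d_i$ that starts in $P_i$ stays within distance $d_i$ of $P_{i-1}$. It therefore stays in $U_i$ and ends at level at least $a_i-d_i$. Thus $\operatorname{dist}(T_i,P_i)>d_i$. For $j>i$, every vertex of $T_j$ is within distance $d_j\le d_i-2r$ of $P_{j-1}\subseteq P_i$. Hence $\operatorname{dist}(T_i,T_j)>2r$.

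Finally, $F$ is connected and has diameter more than $R\ge t(2y+2r+1)$. For a suitable $u\in F$, the function $\operatorname{dist}(u,\cdot)$ therefore takes all the values $0,\dots,R$ on $F$. Choose $u_j\in F$ at distance $(j-1)(2y+2r+1)$ from $u$, and let $Y_j=B(u_j,y)$, for $j\in[t]$. These balls are pairwise at distance more than $2r$, and each meets every $T_i$. This gives (1). □

### 7.3 Building a Scaffold

In each partition from Lemma 7.2, we contract the parts and apply the ordinary theorem of Menger. This controls the congestion on the balls that the partition does not split. We then average over the partitions. For this to work, all partitions must use the same terminals, which the next lemma provides. Its proof is a standard uncrossing argument from the theory of tangles [15], applied to several partitions at once.

For a partition $\pi$ of $V(H)$ into connected sets, let $H/\pi$ be the graph obtained by contracting the parts. A set $A\subseteq V(H)$ is *linked in $\pi$* if, for all disjoint $A',A''\subseteq A$ of equal size, $H/\pi$ has $|A'|$ vertex-disjoint paths from the parts meeting $A'$ to the parts meeting $A''$.

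**Lemma 7.3.** *Let $\pi_1,\dots,\pi_p$, with $p\ge2$, be partitions of $V(H)$ into connected sets of diameter at most $R$. Suppose that some weight function $\mu$ has no balanced separator contained in $ph$ balls of radius $R$. Then there is a set of $h$ vertices that is linked in every $\pi_j$.*

*Proof.* Let $S$ be a set of at most $ph$ parts, taken from any of the partitions. Deleting these parts from $H$ leaves a unique component $\beta(S)$ of weight more than $\mu(V(H))/2$. If $S\subseteq S'$, then $\beta(S')\subseteq\beta(S)$. If all parts in $S$ belong to one partition $\pi$, then $\beta(S)$ is a union of parts of $\pi$.

Call $A$ *free in $\pi$* if $|A\setminus\beta(S)|\le|S|$ for every set $S$ of at most $ph$ parts of $\pi$.

A free set with at most $h$ vertices is linked. Indeed, let $A',A''\subseteq A$ be disjoint and of equal size, and let $S$ consist of fewer than $|A'|$ parts. Then the connected set $\beta(S)$ meets both $A'$ and $A''$, so $S$ does not separate them. Menger's theorem gives the paths.

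The empty set is free in every partition. It remains to show that a set $A$ with $|A|<h$ that is free in every partition can be enlarged.

Fix a partition $\pi$. Call a set $S$ of its parts *tight* if $|A\setminus\beta(S)|=|S|$. The empty set is tight, and tight sets have fewer than $h$ parts. For a union $W$ of parts, let $\partial W$ be the set of parts outside $W$ that are adjacent to $W$. The function $|\partial W|$ is submodular.

Let $S$ and $S'$ be tight, and put $X=\beta(S)$ and $X'=\beta(S')$. Let $W$ be either $X\cap X'$ or $X\cup X'$. Then $\partial W\subseteq S\cup S'$, so $\beta(\partial W)$ contains $\beta(S\cup S')$, which is a nonempty subset of $W$. As $\beta(\partial W)$ is connected and avoids $\partial W$, it is contained in $W$. Hence

$$|A\setminus W|\le|A\setminus\beta(\partial W)|\le|\partial W|. \tag{1}$$

On the other hand,

$$|A\setminus(X\cap X')|+|A\setminus(X\cup X')|=|S|+|S'|\ge|\partial X|+|\partial X'|\ge|\partial(X\cap X')|+|\partial(X\cup X')|.$$

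So equality holds in (1) for both choices of $W$. In particular, $S''=\partial(X\cap X')$ is tight and $\beta(S'')\subseteq X\cap X'$. It follows that there is a tight set $S_\pi$ with $\beta(S_\pi)\subseteq\beta(S)$ for every tight set $S$.

Choose $v\in\beta(S_{\pi_1}\cup\dots\cup S_{\pi_p})$. Then $v\in\beta(S)$ for every tight set $S$ of every partition, so $A\cup\{v\}$ is free in every partition. Finally, $v\notin A$, because a single part containing a vertex of $A$ is a tight set. □

*Proof (of Theorem 3.4).* For the second statement, note that the $Km$ sets of a scaffold are connected and pairwise intersect, by (S1). Some bag of any tree decomposition meets all of them. By (S2), a bag contained in $w$ balls of radius $r$ meets at most $3wm$ of them. Hence $w\ge K/3$.

For the first statement, apply Lemma 7.2 with $t=K^2$ and $q=2Kt$.

Suppose that its first outcome holds. Assign a different set $Y_{ab}$ among $Y_1,\dots,Y_t$ to each unordered pair $\{a,b\}\subseteq[K]$, and pick $z_{ab}\in Y_{ab}$. Let $m=1$ and

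$$X_{a,1}=T_a\cup\bigcup_{b\neq a}Y_{ab}.$$

These sets are connected and satisfy (S1). A ball of radius $r$ meets at most one $T_a$ and at most one $Y_{ab}$, so it meets at most three of the sets $X_{a,1}$. This is a scaffold.

Suppose now that the second outcome holds, with partitions $\pi_1,\dots,\pi_p$, where $p=q^t$. Every ball of radius $r$ is split in at most $p/(2K)$ of them. Put

$$\ell=2K^2,\qquad h=\binom K2(\ell+1),\qquad w=ph.$$

If every weight function has a balanced separator contained in $w$ balls of radius $R$, then Theorem 3.5 gives a $(15w^4,30w^3R)$-decomposition. As $w$ and $R/r$ depend only on $K$, we are done in this case.

Otherwise, Lemma 7.3 gives a set of $h$ vertices that is linked in every partition. Divide it into sets $Z,A_1,\dots,A_\ell$ of size $\binom K2$, and name the vertices of $Z$ as $z_{ab}$. For each partition $\pi$, we construct $\ell$ connected sets for each $a\in[K]$, using two kinds of paths in $H/\pi$.

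- **Spreading paths.** For each $j\in[\ell]$, take disjoint paths $P_{z,j}$, for $z\in Z$, that link $Z$ to $A_j$. Let $e(z,j)\in A_j$ be the vertex at which $P_{z,j}$ ends, and let $E_z=\{e(z,j):j\in[\ell]\}$. The sets $E_z$ have size $\ell$ and are pairwise disjoint.

- **Connecting paths.** For each $a\in[K]$, let $Z_a=\{z_{ab}:b\neq a\}$, and fix a vertex $z^a\in Z_a$. For every other $z\in Z_a$, take disjoint paths $Q_{a,z,j}$, for $j\in[\ell]$, that link $E_{z^a}$ to $E_z$. Number them so that $Q_{a,z,j}$ joins $e(z^a,j)$ to $e(z,\tau_{a,z}(j))$, where $\tau_{a,z}$ is a permutation of $[\ell]$.

Let $X_{a,(\pi,j)}$ be the union of the parts on the path $P_{z^a,j}$ and on the paths $Q_{a,z,j}$ and $P_{z,\tau_{a,z}(j)}$, for $z\in Z_a\setminus\{z^a\}$. This set is connected and contains $Z_a$. So (S1) holds, with $m=p\ell$.

It remains to verify (S2). Fix a partition $\pi$ and one of its parts. The part lies on at most $\ell$ spreading paths, one for each $j$. A spreading path that starts at $z_{ab}$ is used by exactly two sets, one belonging to $a$ and one to $b$. The part also lies on at most $K^2=\ell/2$ connecting paths, one for each pair $(a,z)$, and each connecting path is used by one set. Thus the part meets at most $5\ell/2$ of the sets constructed for $\pi$.

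A ball of radius $r$ that is not split by $\pi$ therefore meets at most $5\ell/2$ of these sets. A ball that is split by $\pi$ meets at most all $K\ell$ of them. In total, any ball of radius $r$ meets at most

$$p\cdot\frac{5\ell}{2}+\frac{p}{2K}\cdot K\ell=3p\ell=3m$$

sets, which proves (S2). □

## 8 Conclusions

We have classified formation problems by the stretch that fixed-parameter algorithms can achieve. Treewidth governs exact solutions, and coarse treewidth governs approximate ones at every scale. The proof shows that coarse treewidth, like treewidth, has dual descriptions by separators and by highly connected obstructions. Several questions remain.

- Our lower bound is for agents with prescribed roles. For interchangeable agents we have only the algorithm of Section 2.1, because longer links may allow the agents to switch to a different and easier target configuration. Is there a dichotomy in that model?

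- Scaffolds are fractional. Does Theorem 3.4 hold with $m=1$ if the constant $3$ in (S2) is replaced by a larger absolute constant?

- Our proof gives $\kappa(K)=2^{O(K^2\log K)}$, whereas the bounds of Theorem 3.5 are polynomial. Can $\kappa(K)$ be made polynomial?
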